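# Recognizing configuration spaces of closed manifolds via obstruction theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for $n\geq 6$ a simply connected right module of configuration space type over the little $n$-disks operad, of finite type and with nonzero $n$-th homology, consists of the configuration spaces of a closed topological $n$-manifold. No duality is assumed. We also characterize the modules of a class of compact manifolds of handle codimension two with arbitrary fundamental group.

## 1. Introduction

Let $M$ be a smooth $n$-manifold and write
$$\mathrm{Conf}_r(M)=\{(x_1,\dots,x_r)\in M^r\mid x_i\neq x_j\text{ for }i\neq j\}.$$
The framed versions of these spaces form a right module over the framed little $n$-disks operad. Equivalently, they form a presheaf $E_M=\mathrm{Emb}(-,M)$ on the $\infty$-category $\mathrm{Disk}_n$ of finite disjoint unions of open $n$-disks.

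We call any presheaf $X$ on $\mathrm{Disk}_n$ with $X(\emptyset)\simeq *$ a *module*. A module has "configuration spaces" $X_r$, an underlying space $K=X_1$, and a tangent bundle over $K$. Willwacher [Wi] singled out the modules of *configuration space type*: those for which gluing the diagonals into $X_r$, as the operad action prescribes, yields $K^r$. Every $E_M$ has this property. Two problems measure how closely modules reflect manifolds.

- Problem A: Which maps of modules come from embeddings?
- Problem B: Which modules come from manifolds?

Problem A is the convergence problem of embedding calculus [We, BW, Tu]. Goodwillie, Klein and Weiss [GW, GK] solved it for sources of handle dimension at most $n-3$. Krannich and Kupers [KK2] extended their result to sources whose boundary carries the tangential 2-type. Convergence fails in general [KK1].

Less is known about Problem B. Kupers' survey [Ku] discusses necessary conditions in the closed case, among them Poincaré duality. Operads and modules with prescribed duality were studied by Malin [Ma]. The homotopy invariance problem (see [I] for recent progress) compares two manifolds that are already given.

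Rationally, modules of configuration space type are described by Maurer–Cartan elements in a graph complex [Wi], or by homotopy Frobenius algebras [NW]. At that level the condition is weak. Every dg commutative algebra, with the zero diagonal element, underlies such a comodule [Wi, Section 5.4].

Integrally the situation is very different. Our main result is the following.

**Theorem 1.1.** *Let $n\geq6$ and let $X$ be a module of configuration space type. Suppose that $K=X_1$ is simply connected with finitely generated homology groups, that $H_n(K;\mathbb Z)\neq0$, and that the tangent bundle has $w_2=0$. Then there is a compact smooth simply connected $n$-manifold $M_0$, bounded by a homotopy sphere, with the following properties.*

*(a) The module $X^\circ$ obtained from $X$ by removing a point is equivalent to $E_{M_0}$. Among such manifolds, this determines $M_0$ up to diffeomorphism.*

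*(b) Let $M=M_0\cup\mathrm{cone}(\partial M_0)$, a closed topological manifold. There are equivalences*
$$X_r\simeq \mathrm{Conf}_r(M)\qquad\text{for all }r,$$
*coherently compatible with permuting and forgetting points.*

For modules over the unframed little disks operad, the main setting of [Wi], the condition on $w_2$ is automatic. If in addition $n$ is odd, then $M$ is smoothable (Corollary 8.1).

We deduce Theorem 1.1 from a result for manifolds with boundary. Call a compact connected smooth $n$-manifold $M$ *admissible* if

- $\partial M$ is nonempty and connected,
- $\pi_1\partial M\to\pi_1M$ is an isomorphism, and
- $w_2$ takes the same set of values on $\pi_2\partial M$ as on $\pi_2M$.

This is the tangential 2-type condition of [KK2].

A module of configuration space type with $K$ connected and $\pi=\pi_1K$ has a diagonal class $\Delta$ (Section 4.4). Slant product with $\Delta$ gives a map $\pi_2K\to H^{n-2}(K;\mathbb Z\pi)$. We say that $X$ *has dual spheres* if the restriction of this map to the kernel of $w_2$ is onto.

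**Theorem 1.2.** *For $n\geq6$ the functor $M\mapsto E_M$ is an equivalence between the following $\infty$-categories:*

- *admissible $n$-manifolds, with embeddings of their interiors as morphisms;*
- *modules of configuration space type that have dual spheres and whose underlying space is equivalent to a finite connected complex of dimension at most $n-2$.*

Full faithfulness is the theorem of Krannich and Kupers, and we recall a short proof. The new statement is essential surjectivity.

The proof builds a handle decomposition inside $X$, following the pattern of Wall's embedding theorem for thickenings [Wa1]. There is no general position argument in $X$. Instead we solve for the attaching map of a handle and for its map to $X$ simultaneously. For this combined problem the obstructions vanish, by Goodwillie's disjunction lemma for concordances. The estimate just reaches handles of index $n-2$, which Theorem 1.1 requires. Their attaching spheres have codimension two, and we embed them together with their dual spheres.

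Theorem 1.1 does not assert that $X$ is the module of a closed *smooth* manifold. At the cone point we identify the configuration spaces, but not the operad action. We also leave open the closed case when $w_2\neq0$ or $\pi_1\neq1$.

## 2. Notation and conventions

### 2.1. General conventions

We fix $n\geq6$. Limits, colimits and fibers are taken in the homotopical sense. A map is $c$-connected if all its fibers are $(c-1)$-connected. Relative homology of a map means the homology of its mapping cone. Corners are smoothed tacitly.

The handle dimension of a compact manifold is the least $p$ such that it can be built from handles of index at most $p$. If an $n$-manifold $A$ has handle dimension at most $n-3$, then $\partial A\to A$ is 2-connected.

We use Whitehead's theorem in the following form.

**(H)** Let $Y\to Y'$ be a map over $B$, with $Y\to B$ and $Y'\to B$ both 2-connected. If it is a homology isomorphism for all local systems on $B$, then it is an equivalence.

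### 2.2. Cubes

A $k$-cube is a contravariant functor $S\mapsto Y_S$ on the subsets of $\underline k=\{1,\dots,k\}$. It is $c$-cartesian if $Y_{\underline k}\to\lim_{S\subsetneq\underline k}Y_S$ is $c$-connected. A map of $k$-cubes is regarded as a $(k+1)$-cube. We recall the following facts from [G2, Sections 1 and 2].

**(C1)** Let $Y\to Y'$ be a map of cubes.

- It is $c$-cartesian if and only if all its cubes of fibers are.
- If it and $Y'$ are $c$-cartesian, then so is $Y$.
- If $Y$ is $c$-cartesian and $Y'$ is $(c+1)$-cartesian, then the map is $c$-cartesian.
- If a composite $Y\to Y'\to Y''$ is $c$-cartesian and $Y'\to Y''$ is $(c+1)$-cartesian, then $Y\to Y'$ is $c$-cartesian.

**(C2)** A strongly cocartesian cube whose initial edges are $c_i$-connected is $(1+\sum(c_i-1))$-cartesian [G2, Theorem 2.3].

**(C3)** Suppose that for each nonempty $T\subset\underline k$ the face $(Y_S)_{S\subset T}$ is $(1+|T|)$-cartesian. Then $Y$ is $2k$-cocartesian. This is a case of [G2, Theorem 2.6].

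Maps that are $c$-connected are closed under base change, composition and passage to the limit of a tower. The same therefore holds for $c$-cartesian maps of cubes.

### 2.3. Modules

For a module $X$ and an $n$-manifold $V$ we put $X(V)=\mathrm{Map}(E_V,X)$, using the interior if $V$ has boundary. For compact $A$, let $A^+$ be $A$ with an open external collar. Since $X(A^+)\simeq X(A)$, we regard a point of $X(A)$ as given on $A^+$.

Applying [L, Theorem A.3.1] to framed configuration spaces gives the following descent property.

**(W)** Let $\mathcal U$ be a poset of open subsets of $V$. Suppose that for every finite $S\subset V$ the members containing $S$ form a weakly contractible poset. Then $E_V\simeq\mathrm{colim}_{U\in\mathcal U}E_U$, and hence $X(V)\simeq\lim_{U\in\mathcal U}X(U)$.

In all our applications these posets are directed upwards or downwards.

Set $X_r=X(\underline r\times\mathbb R^n)_{hO(n)^r}$ and $K=X_1$. The map $K\to BO(n)$ defines the tangent bundle. For a functor $\Phi$ from $\mathrm{Disk}_n$ to spaces let
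$$X\otimes\Phi=\operatorname*{colim}_{E_U\to X}\Phi(U).$$
For example, $X\otimes\mathrm{Conf}_r\simeq X_r$.

**Definition 2.1** ([Wi, Section 4.2]). A module $X$ is of *configuration space type* if $X\otimes(-)^r\to K^r$ is an equivalence for all $r$.

In [Wi] the left side is the derived induction of $X$ to the commutative operad. The two descriptions agree, since both preserve colimits and send $E_U$ naturally to $\pi_0(U)^r$. Manifolds give modules of configuration space type [Wi, Section 4.2].

For $f\in X(A)$ define the *complement* of $A$ in $X$ by
$$X^A(U)=\mathrm{fib}_f\big(X(A\sqcup U)\to X(A)\big),\qquad K\setminus A=(X^A)_1 .$$
By (W), the same formula computes $X^A(V)$ for every manifold $V$. If $A\subset V$ is compact and $f$ is extended to $V$, we obtain a map $E_{V\setminus A}\to X^A$. In particular there is a map $\partial A\simeq A^+\setminus A\to K\setminus A$.

If $A$ is a union of disks with set of centers $S$, we also write $K\setminus S$. This is the fiber of $X_{|S|+1}\to X_{|S|}$. If $A$ is a single disk, we write $X^\circ$ for $X^A$.

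### 2.4. Recollections on embeddings

Call a compact $d$-manifold $P$ *convergent* if $\mathrm{Emb}(P,N)\to\mathrm{Map}(E_P,E_N)$ is an equivalence for every $d$-manifold $N$ without boundary.

**Theorem 2.2** (Goodwillie–Klein–Weiss [GW, GK]). *For $d\geq4$, a compact $d$-manifold of handle dimension at most $d-3$ is convergent. Embedding calculus also converges for arcs with fixed ends in a $d$-manifold with boundary.*

For $D\subset N$, let $\mathrm{CE}(D,N)$ be the space of concordance embeddings. These are the embeddings $e\colon D\times I\to N\times I$ that are standard near $D\times0$ and satisfy $e^{-1}(N\times i)=D\times i$ for $i=0,1$. We may require them to be cylindrical near $D\times1$. For disjoint sets $D_1,\dots,D_k$ we write $D_S=\bigcup_{i\in S}D_i$.

**Theorem 2.3** (Goodwillie [G1]). *Let $D_1,\dots,D_k$, $k\geq1$, be disjoint codimension zero disks in a closed $(n-1)$-manifold $N$. Then the cube $S\mapsto\mathrm{CE}(D_S,N)$ is $k(n-3)$-cartesian.*

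In its usual form, stated in [GKK, Section 2.5], the result says that the $(k-1)$-cube $S\mapsto \mathrm{CE}(D_k,N\setminus D_S)$ is $k(n-3)$-cartesian. By isotopy extension, this is the cube of fibers of the map forgetting $D_k$. The space $\mathrm{CE}(D_{\underline{k-1}},N)$ is connected by Hudson's theorem (loc. cit.), so (C1) gives our formulation.

The next lemma is the form in which we use the improved convergence of [KK2].

**Lemma 2.4.** *Let $d\geq5$, and let $P'$ be obtained from a compact $d$-manifold $P$ by surgery on disjoint framed 2-spheres in the interior. If $P'$ is convergent, then so is $P$.*

*Proof.* Write $P=\nu\cup R$ and $P'=\nu'\cup R$, where $\nu$ and $\nu'$ are unions of copies of $S^2\times D^{d-2}$ and $D^3\times S^{d-3}$. Both $\nu$ and $\nu'$ have handle dimension at most $d-3$. Let $U\subset R$ range over the disjoint unions of a collar of $\partial\nu$ with finitely many disks. By (W) and Theorem 2.2,
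$$\mathrm{Map}(E_P,E_N)\simeq\lim_U\mathrm{Emb}(\nu\cup U,N).$$
Fix an embedding $\nu\to N$ and let $N_0$ be the closure of its complement. Over this embedding, the comparison map for $P$ induces on fibers the map
$$\mathrm{Emb}_{\partial\nu}(R,N_0)\to\lim_U\mathrm{Emb}_{\partial\nu}(U,N_0).$$
The comparison map for $P'$ and the target $\nu'\cup N_0$ induces the same map over the inclusion of $\nu'$. Hence it is an equivalence. ∎

In particular, a disjoint union of copies of $(S^2\times S^{d-2})\setminus\mathring D^d$ is convergent for $d\geq5$, because surgery turns it into a union of disks.

## 3. A connectivity estimate in manifold calculus

Let $Z$ be a smooth manifold with compact, possibly empty, boundary. We consider contravariant functors on the open subsets of $Z$ containing $\partial Z$. Such a functor is *good* if it sends isotopy equivalences to equivalences and increasing unions to limits.

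Let $T_rF(V)$ be the limit of $F(U)$ over the $U\subset V$ consisting of a collar of $\partial Z$ and at most $r$ disks, and put $T_\infty F=\lim_rT_rF$. For good $F$, the functor $T_rF$ is good and polynomial of degree at most $r$ [We].

We call a functor *linear* if it is given by sections of a fibration over $Z$, prescribed on $\partial Z$. A linear functor $G$ satisfies $T_\infty G\simeq G$, and its cubes on two or more disjoint disks are cartesian.

A *handlebody* in $Z$ is a compact codimension zero submanifold obtained by attaching handles to a collar of $\partial Z$. We evaluate functors on its interior in $Z$. The following lemma is a relative version of the handle induction in [GW].

**Lemma 3.1.** *Let $F\to G$ be a map of good functors, and let $a,\rho$ be integers. Suppose that for every collar $L_0$ and all disjoint disks $D_1,\dots,D_s$ outside it, $s\geq1$, the map of cubes*
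$$F(L_0\sqcup D_S)\to G(L_0\sqcup D_S)$$
*is $(a+s\rho)$-cartesian. Let $L$ be a handlebody with handles of index at most $\rho$.*

*(a) If $h_1,\dots,h_k$, $k\geq1$, are disjoint handles of indices $p_i\leq\rho$ attached to $L$, then*
$$T_\infty F(L\cup h_S)\to T_\infty G(L\cup h_S)$$
*is $(a+\sum_i(\rho-p_i))$-cartesian.*

*(b) If $F\to G$ is an equivalence on collars, then $T_\infty F(L)\to T_\infty G(L)$ is $a$-connected.*

We call the cubes in the hypothesis the *disk cubes*.

*Proof.* Part (b) follows from the case $k=1$ of (a), by adding the handles of $L$ one at a time.

For (a), put $F_r=T_rF\times_{T_rG}T_\infty G$, so that $T_\infty F=\lim_rF_r$. The map $F_0\to T_\infty G$ is a base change of a map of constant functors, so it gives cartesian maps of cubes. The map $F_r\to F_{r-1}$ is a base change of
$$T_rF\to T_{r-1}F\times_{T_{r-1}G}T_rG .$$
The disk cubes of this last map are cartesian for $s\neq r$, and $(a+r\rho)$-cartesian for $s=r$. By the closure properties in Section 2.2, we may therefore assume that $F$ and $G$ are polynomial of degree at most $r$.

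The assertion then holds for $k>r$. We argue by downward induction on $k$, and for fixed $k$ by induction on $\sum p_i$.

Suppose first that all $p_i=0$. If $L$ is a collar, we use the hypothesis. Otherwise write $L=L'\cup h$ and induct on the number of handles of $L$. The restriction from the cube for $L$ to the cube for $L'$ is the cube for the $k+1$ handles $h,h_1,\dots,h_k$ attached to $L'$. It is $(a+k\rho)$-cartesian, so (C1) applies.

Now suppose $p=p_k>0$, and put $c=a+\sum(\rho-p_i)$. Cut $h_k$ in half. This decomposes it into a $(p-1)$-handle $g$ and two disjoint $p$-handles $h',h''$, either of which cancels $g$. Let $Y(-)$ denote the cube formed from $F\to G$ and $h_1,\dots,h_{k-1}$, and consider
$$\begin{array}{ccc}
Y(L\cup h_k)&\to&Y(L\cup g\cup h')\simeq Y(L)\\
\downarrow&&\downarrow\\
Y(L)\simeq Y(L\cup g\cup h'')&\to&Y(L\cup g).
\end{array}$$
The whole diagram is $c$-cartesian by the case of $k+1$ handles. The bottom map is a section of $Y(L\cup g)\to Y(L)$, which is $(c+1)$-cartesian by induction on the indices. By (C1) the bottom map is $c$-cartesian, and hence so is the top map. ∎

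## 4. Properties of modules of configuration space type

### 4.1. Removing points

Let $S(T_i)\to X_r$ be the sphere bundle of the tangent bundle at the $i$-th point.

**Lemma 4.1.** *For $X$ of configuration space type there is a pushout square, natural in $X$,*
$$\begin{array}{ccc}
\coprod_{i=1}^rS(T_i)&\to&X_{r+1}\\
\downarrow&&\downarrow\\
\coprod_{i=1}^rX_r&\to&X_r\times K .
\end{array}\tag{4.1}$$
*On the $i$-th summand, the bottom map is the graph of the projection to the $i$-th point.*

*Proof.* Let $Y\subset Y'$ be a closed smooth submanifold with normal bundle $\xi$. The real oriented blow-up exhibits $Y'$ as the homotopy pushout of $Y'\setminus Y\leftarrow S(\xi)\to Y$. This is natural and continuous for open embeddings. Apply it to $\mathrm{Conf}_{r+1}(U)\subset\mathrm{Conf}_r(U)\times U$ and then apply $X\otimes-$. We obtain (4.1), with $X\otimes(\mathrm{Conf}_r\times\mathrm{id})$ in the lower right corner.

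It remains to show that
$$\theta_\Phi\colon X\otimes(\Phi\times\mathrm{id})\to(X\otimes\Phi)\times K$$
is an equivalence for $\Phi=\mathrm{Conf}_r$. It is one for $\Phi=(-)^r$ by hypothesis. We induct on $r$.

Let $\Phi_j(U)\subset U^r$ consist of the tuples with at least $j$ distinct entries. For $j<r$, the difference $\Phi_j\setminus\Phi_{j+1}$ is a closed submanifold of $\Phi_j$ and a disjoint union of copies of $\mathrm{Conf}_j$. By induction, $\theta$ is an equivalence for these. Their normal sphere bundles are pulled back from $BO(n)^j$. Since colimits of spaces commute with base change, $\theta$ is an equivalence for the sphere bundles as well.

Both sides of $\theta_\Phi$ preserve pushouts in $\Phi$. Mayer–Vietoris now shows, successively for $j=1,\dots,r$, that $\theta_{\Phi_j}$ is a homology isomorphism for all local systems on $K^{r+1}$.

Finally, $\Phi_r=\mathrm{Conf}_r\to(-)^r$ is $(n-1)$-connected, and colimits preserve connectivity. So the source and target of $\theta_{\Phi_r}$ are $(n-1)$-connected over $K^{r+1}$, and (H) applies. ∎

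**Definition 4.2.** A module $X$ is *excisive* if for every $U\in\mathrm{Disk}_n$, every point of $X(U)$ and every finite $S\subset U$, the square
$$\begin{array}{ccc}U\setminus S&\to&U\\ \downarrow&&\downarrow\\ K\setminus S&\to&K\end{array}$$
is a pushout.

Modules of configuration space type are excisive. To see this, take the fiber of (4.1) over the configuration $S$, both for $E_U$ and for $X$. This shows that both rows are obtained by attaching the same $n$-cells.

### 4.2. Comparison of modules

Write $U_S=S\times\mathbb R^n$.

**Lemma 4.3.** *Let $X$ be excisive.*

*(a) For a configuration of $s\geq1$ points, the cube $S\mapsto K\setminus S$ is $(1+s(n-2))$-cartesian. For $s\geq2$, the $s$-cube $S\mapsto X(U_S)$ is $(1+(s-1)(n-2))$-cartesian.*

*(b) Let $X'\to X$ be a map of excisive modules with connected underlying spaces. Suppose that $K'\to K$ is $c$-connected, $c\geq1$. Then for $s\geq1$ the map of $s$-cubes $X'(U_S)\to X(U_S)$ is $((s-1)(n-2)+c)$-cartesian.*

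*(c) If in (b) the map $K'\to K$ is an equivalence, then so is $X'\to X$.*

*Proof.* Let $T\subset S\subset U$. The map
$$(K\setminus S)\cup_{U\setminus S}(U\setminus T)\to K\setminus T$$
becomes an equivalence after attaching the $n$-cells at $T$ to both sides. By (H) it is an equivalence. Thus the cube $T\mapsto K\setminus T$ is a cobase change of the cube $T\mapsto U\setminus T$. It is strongly cocartesian with $(n-1)$-connected edges, so (C2) gives the first assertion of (a).

Taking fibers of the map forgetting the last point gives the second assertion for the cube $X_S$. The map $X(U_S)\to X_S$ is a base change of $*\to BO(n)^S$, which is cartesian for $s\geq2$. This proves (a).

The map in (b) is a base change of $X'_S\to X_S$. Forget the last point, and take fibers over $x\in X'_{s-1}$. We obtain the $s$-cube
$$T\mapsto(K'\setminus x_T\to K\setminus x_T),\qquad T\subset\underline{s-1}.$$
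It is strongly cocartesian by the first paragraph. Of its initial edges, $s-1$ are $(n-1)$-connected. The remaining one is $K'\setminus x\to K\setminus x$. This has the same effect on fundamental groups as $K'\to K$, and the same relative homology with local coefficients. It is therefore $c$-connected, and (C2) gives (b).

Part (c) follows from (b) for all $c$, by induction on $s$. ∎

### 4.3. Removing handlebodies

When $X$ comes from a manifold, the pushout below amounts to the description of complements by Tillmann and Weiss [TW].

**Proposition 4.4.** *Let $X$ be excisive and fix a point of $X(V)$. Let $A\subset V$ be a compact codimension zero submanifold of handle dimension at most $n-3$. Then $K\setminus A\to K$ is 2-connected, the square*
$$\begin{array}{ccc}V\setminus A&\to&V\\ \downarrow&&\downarrow\\ K\setminus A&\to&K\end{array}\tag{4.2}$$
*is a pushout, and $X^A$ is excisive.*

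In particular, $K\simeq(K\setminus A)\cup_{\partial A}A$.

*Proof.* By (W), the functor $F(L)=K\setminus L$ on open subsets of $V$ is good and agrees with $T_\infty F$. By Lemma 4.3(a), we may apply Lemma 3.1 to $F\to*$ with $a=1$ and $\rho=n-2$. We conclude that for a handlebody $L$ and $k$ further disjoint handles, all of index at most $n-3$,
$$S\mapsto K\setminus(L\cup h_S)\quad\text{is $(1+k)$-cartesian.}\tag{4.3}$$
The case $k=1$ shows that $K\setminus A\to K$ is 2-connected. By (C3), the cubes (4.3) are also $2k$-cocartesian.

Fix a local system on $K$, and let $\Psi(A)$ be the total cofiber of the square of chain complexes obtained from (4.2). We claim that $\Psi(A)$ is acyclic. We induct on the largest handle index $p$, and then on the number of $p$-handles. For $p=0$ the claim is excisiveness.

Let $A=A'\cup h$, where $h$ has index $p>0$, and fix $k\geq2$. Cut the core of $h$ by $k-1$ parallel hyperplanes. This writes $A=L\cup h_1\cup\dots\cup h_k$, where $L$ is $A'$ with $k-1$ handles of index $p-1$ attached, and the $h_i$ are disjoint $p$-handles.

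For $S\neq\underline k$, all handles in $h_S$ cancel against the new $(p-1)$-handles. So $\Psi(L\cup h_S)$ is acyclic by induction. Hence the total cofiber of $S\mapsto\Psi(L\cup h_S)$ is the $k$-fold suspension of $\Psi(A)$.

On the other hand, the cube $V\setminus(L\cup h_S)$ is cocartesian, and (4.3) is $2k$-cocartesian. So this total cofiber has no homology in degrees at most $2k$. Therefore $\Psi(A)$ has no homology in degrees at most $k$. As $k$ is arbitrary, the claim follows.

The map $V\setminus A\to V$ is 2-connected, so (H) shows that (4.2) is a pushout.

Finally, a point of $X^A(U)$ gives a point of $X(A^+\sqcup U)$. Let $D_S\subset U$ be a union of small disks around a finite set $S$. Apply the claim to the submanifolds $A$ and $A\sqcup D_S$ of $A^+\sqcup U$. It follows that
$$H_*(U,U\setminus S)\to H_*(K\setminus A,\,K\setminus(A\sqcup D_S))$$
is an isomorphism for all local systems on $K$. By (H), $X^A$ is excisive. ∎

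### 4.4. The diagonal class

Let $X$ be excisive with $K$ connected. Let $\tilde K$ be the universal cover, and orient the tangent bundle over it. Regard $\mathbb Z\pi$ as the local system on $K$ whose stalk at $y$ is freely generated by the lifts of $y$.

The pair $(K\times\tilde K,\,X_2\times_K\tilde K)$ fibers over $\tilde K$ with fibers $(K,K\setminus y)$. Each fiber consists of one relative $n$-cell. The lift of $y$ and the orientation determine a generator of $H^n(K,K\setminus y;\mathbb Z\pi)$. By the Serre spectral sequence, these generators come from a unique Thom class. Its image
$$\Delta\in H^n(K\times\tilde K;\mathbb Z\pi)$$
is the *diagonal class*, an integral counterpart of the diagonal element of [Wi]. It defines maps
$$\Delta/-\colon H_i(\tilde K)\to H^{n-i}(K;\mathbb Z\pi).$$

By uniqueness, the Thom class is natural in $X$, if covers and coefficients are pulled back. For $X=E_M$ with $M$ compact, $\Delta/-$ is up to sign the composite
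$$H_i(\tilde M)\to H_i(\tilde M,\partial\tilde M)\cong H^{n-i}(M;\mathbb Z\pi)\tag{4.4}$$
with Poincaré duality.

## 5. Obstruction theory for attaching maps

In this section $X$ is excisive, $A$ is a compact $n$-manifold of handle dimension at most $n-3$, and $f\in X(A)$. We put $C=K\setminus A$.

### 5.1. Cylinders and 1-handles

Let $Q\subset\partial A$ be compact of codimension zero, and let $\alpha\colon Q\to\partial A\setminus Q$ be an embedding. Add a closed external collar to $A$. To its outer boundary attach $Q\times I$, by the inclusion on $Q\times0$ and by $\alpha$ on $Q\times1$. Call the result $A_\alpha$, and set
$$\mathrm{Ext}(\alpha)=\mathrm{fib}_f\big(X(A_\alpha)\to X(A)\big).$$
Below we omit the collar from the notation.

A point of $\mathrm{Ext}(\alpha)$ gives a map $A_\alpha\setminus A\to C$. This is a homotopy in $C$ from the inclusion of $Q$ to $\alpha$, which we call its *track*.

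Suppose that $Q$ is a union of $k$ disks. For an open set $J\subset\underline k\times I$ containing the endpoints, let $\hat J\subset Q\times I$ be its preimage. Let $F_\alpha(J)$ be the space of extensions of $f$ to $A\cup\hat J$. By (W), $F_\alpha$ is good and agrees with $T_\infty F_\alpha$. If $J$ consists of a collar and $s$ intervals, the collar can be absorbed into $A$. This gives equivalences, compatible with omitting intervals,
$$F_\alpha(J)\simeq X^A(U_{\underline s}).\tag{5.1}$$

**Lemma 5.1.** *Let $Q$ be a disk and let $\gamma$ be a path in $C$ from its center to a point $y\in\partial A\setminus Q$. Then there are an embedding $\alpha$ centered at $y$ and a point of $\mathrm{Ext}(\alpha)$ with track homotopic to $\gamma$.*

*Proof.* Choose the orientation of $\alpha$ so that $\gamma$ lifts to a path in the frame bundle $X^A(\mathbb R^n)$ between the frames at the two ends of the handle. Let $G$ be the linear functor of maps $J\to X^A(\mathbb R^n)$ with these boundary values. Restriction to the core gives a map $F_\alpha\to G$.

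Its disk cubes are cartesian for $s=1$. For $s\geq2$ they are $s$-cartesian, by (5.1), Proposition 4.4 and Lemma 4.3(a). By Lemma 3.1(b) with $a=0$ and $\rho=1$, the map $F_\alpha(I)\to G(I)$ is onto on components. ∎

### 5.2. The attachment theorem

**Theorem 5.2.** *Let $1\leq q\leq n-3$, and let $N$ be a component of $\partial A$ such that $N\to C$ is $q$-connected. Let $P\subset\partial A\setminus N$ be a compact convergent codimension zero submanifold of handle dimension at most $q$. Suppose we are given a homotopy in $C$ from the inclusion of $P$ to a map $P\to N$.*

*Then there are an embedding $\alpha\colon P\to N$ and a point of $\mathrm{Ext}(\alpha)$ such that $\alpha$, together with the track, is homotopic to the given data.*

Let $Q\subset P$ be compact of codimension zero. By isotopy extension, the manifolds $A_\alpha$ form a smooth bundle over $\mathrm{Emb}(Q,N)$ containing the trivial bundle with fiber $A$. So the spaces $\mathrm{Ext}(\alpha)$ are the fibers of a fibration
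$$\mathcal A(Q)\to\mathrm{Emb}(Q,N).$$
Restriction to smaller cylinders makes $\mathcal A$ an isotopy invariant contravariant functor of $Q$. We extend it to a good functor on open subsets of the interior of $P$ by taking limits over compact submanifolds.

Let $\mathcal G(Q)$ be the space of homotopy lifts of $Q\to C$ to $N$. This functor is linear, and taking tracks defines a map $\mathcal A\to\mathcal G$. The vanishing of all obstructions is the following statement.

**Proposition 5.3.** *For disjoint disks $D_1,\dots,D_k$ in the interior of $P$, $k\geq1$, the map of cubes $\mathcal A(D_S)\to\mathcal G(D_S)$ is $kq$-cartesian.*

We prove it in the next subsection, and first deduce the theorem.

*Proof of Theorem 5.2.* Apply Lemma 3.1(b) with $a=0$ and $\rho=q$. It shows that the given point of $\mathcal G(P)$ lifts to $T_\infty\mathcal A(P)$. Since $P$ is convergent, the image of this lift in $T_\infty\mathrm{Emb}(P,N)\simeq\mathrm{Map}(E_P,E_N)$ comes from an embedding $\alpha$.

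The fiber of $T_\infty\mathcal A(P)$ over $\alpha$ is the limit, over unions of disks $U\subset P$, of the spaces of extensions of $f$ to $A\cup(U\times I)\subset A_\alpha$. By (W), this limit is $\mathrm{Ext}(\alpha)$. ∎

### 5.3. Proof of Proposition 5.3

We compare $\mathcal A$ with concordance embeddings.

**Step 1: A geometric model.** In each component of $\partial A$ that contains some $D_i$, choose a disk whose interior contains all the $D_i$ in that component. Let $B$ be the union of these disks. The space $C$ is connected. So repeated use of Lemma 5.1 gives an embedding $\alpha_0\colon B\to N$ and an extension of $f$ to $A_{\alpha_0}$.

Let $W=N\times I$. Glue it to $A$ by identifying $N\times1$ with $N$, and $\alpha_0(B)\times0$ with $B$. The inclusion $A_{\alpha_0}\subset A\cup W$ is an isotopy equivalence. Hence $f$ extends to a point $w\in X(A\cup W)$. The induced map $E_W\to X^A$ is given in arity one by $N\to C$, which is $q$-connected.

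Regard the $D_i$ as disks in $N$ via $\alpha_0$. A concordance embedding of $D_S$ with free end $\alpha$ defines an embedding $A_\alpha\to A\cup W$ that fixes $A$. Pulling back $w$ gives a map of cubes
$$\mathrm{CE}(D_S,N)\to\mathcal A(D_S)\tag{5.2}$$
over the cube $\mathrm{Emb}(D_S,N)$.

**Step 2: The map (5.2) is $(kq-1)$-cartesian.** It suffices to check this on the fibers over each $\alpha\in\mathrm{Emb}(D_{\underline k},N)$.

Let $F^W_\alpha(J)$ be the space of embeddings $\hat J\to W$ with the prescribed germs at both ends. This is the functor of embeddings of $J$ with a normal framing. It is a base change of the unframed embedding functor along a map of linear functors. By Theorem 2.2 it agrees with $T_\infty F^W_\alpha$.

The map of fibers of (5.2) is obtained by evaluating $F^W_\alpha\to F_\alpha$ on the cube in which the $k$ intervals are attached, as 1-handles, to a collar of their endpoints. By (5.1), the disk cubes of $F^W_\alpha\to F_\alpha$ are the maps
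$$E_W(U_S)\to X^A(U_S).$$
Both modules are excisive. By Lemma 4.3(b), these maps are $((s-1)(n-2)+q)$-cartesian.

Now apply Lemma 3.1(a) with $a=q-n+2$ and $\rho=n-2$. The map of fibers is $c$-cartesian for
$$c=(k-1)(n-3)+q-1\geq kq-1 .$$

**Step 3: The case $k\geq2$.** Step 2 applies to every nonempty subset of the disks, and $|S|q-1\geq0$. Lifting over one subset at a time, we see that
$$\lim_{S\subsetneq\underline k}\mathrm{CE}(D_S,N)\to\lim_{S\subsetneq\underline k}\mathcal A(D_S)$$
is onto on components.

By Step 2, every fiber of $\mathcal A(D_{\underline k})\to\lim_{S\subsetneq\underline k}\mathcal A(D_S)$ therefore receives a $(kq-1)$-connected map from a corresponding fiber for $\mathrm{CE}$. The latter fiber is $(kq-1)$-connected by Theorem 2.3, because $q\leq n-3$. So the cube $\mathcal A(D_S)$ is $kq$-cartesian. The cube $\mathcal G(D_S)$ is cartesian, and (C1) gives the assertion.

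**Step 4: The case $k=1$.** Write $D=D_1$ and fix $\alpha$. Restriction to the core gives a map of functors on $I$,
$$F^W_\alpha(J)\to F_\alpha(J)\times_{\mathrm{Map}_\partial(J,C)}\mathrm{Map}_\partial(J,W).\tag{5.3}$$
Its disk cubes are cartesian for $s=1$, because the tangent bundle of $W$ is pulled back from $C$. For $s\geq2$ they are $((s-1)(n-2)+q)$-cartesian as in Step 2, since the two mapping space functors are linear. In particular they are always $(q+s)$-cartesian. By Lemma 3.1(b) with $a=q$ and $\rho=1$, the map (5.3) is $q$-connected for $J=I$.

Let $\mathcal G^W(D)$ be the space of homotopy lifts of $D\times0\subset W$ to $N\times1$. It is contractible. Letting $\alpha$ vary in (5.3), we find that
$$\mathrm{CE}(D,N)\to\mathcal A(D)\times_{\mathcal G(D)}\mathcal G^W(D)$$
is $q$-connected. The source is $(n-4)$-connected by Theorem 2.3. The target is a fiber of $\mathcal A(D)\to\mathcal G(D)$, and $\mathcal G(D)$ is connected because $q\geq1$. So all fibers of this map are $(q-1)$-connected, as required. ∎

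## 6. Realization and proof of Theorem 1.2

### 6.1. Handles of index at most $n-3$

**Proposition 6.1.** *Let $X$ be excisive. Let $L$ be a finite connected complex of dimension at most $n-3$, and let $L\to K$ be $(n-3)$-connected. Then there are a compact $n$-manifold $M$ of handle dimension at most $n-3$ and a point of $X(M)$ such that $M\simeq L$ over $K$.*

*Proof.* We may assume that $L$ has one 0-cell, which we realize by a disk. The 1-cells are realized by Lemma 5.1. The required paths exist because complements are 2-connected over $K$.

We add the remaining cells in order of dimension. Suppose that $M$ realizes a subcomplex containing the $(j-1)$-skeleton, where $2\leq j\leq n-3$. The next cell defines a class in $\pi_j(K,M)$.

Put $N=\partial M$. By Proposition 4.4, $K\simeq(K\setminus M)\cup_NM$, and the maps $N\to M$ and $K\setminus M\to K$ are 2-connected. The map $M\to K$ is $(j-1)$-connected. By comparing fundamental groups and relative homology, so is $N\to K\setminus M$. By the Blakers–Massey theorem, our class lifts to $\pi_j(K\setminus M,N)$.

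Choose an $n$-disk $D$ in the external collar of $M$. Put $A=M\sqcup D$ and $C=K\setminus A$. The map $C\to K\setminus M$ is $(n-1)$-connected, since $X^M$ is excisive. So $N\to C$ is $(j-1)$-connected, and our class is represented by a map
$$u\colon(D^j,S^{j-1})\to(C,N).$$

Let $P=S^{j-1}\times D^{n-j}\subset\partial D$ be standard. It is convergent by Theorem 2.2, because $j-1\leq(n-1)-3$. Its core bounds a $j$-disk in $\partial D$. Deform $u$ to agree with this disk near the center of $D^j$. On the remaining annulus, $u$ defines a homotopy in $C$ from the inclusion of $P$ to a map into $N$.

Theorem 5.2 with $q=j-1$ now gives a point of $X(A_\alpha)$. The manifold $A_\alpha$ is $M$ with one $j$-handle attached, and the core of this handle represents the given class. ∎

### 6.2. Handles of index $n-2$

**Theorem 6.2.** *Let $X$ be an excisive module with dual spheres, such that $K$ is equivalent to a finite connected complex of dimension at most $n-2$. Then $X\simeq E_M$ for an admissible manifold $M$.*

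*Proof.* Homology and cohomology have coefficients in $\mathbb Z\pi$. Let $L$ be the $(n-3)$-skeleton of $K$, let $e_1,\dots,e_l$ be the $(n-2)$-cells, and let $e_1^*,\dots,e_l^*$ be the dual cocycles.

**Step 1: Removing the dual spheres.** Choose $\sigma_i\in\pi_2K$ with $w_2(\sigma_i)=0$ and $\Delta/\sigma_i=[e_i^*]$. Realize $L$ by a manifold, using Proposition 6.1. In this manifold, represent the $\sigma_i$ by disjoint embedded spheres. Their normal bundles are trivial. Restricting to tubular neighborhoods gives a point of $X(\nu)$, where
$$\nu=\coprod_{i=1}^lS^2\times D^{n-2}.$$

Put $K'=K\setminus\nu$. By Proposition 4.4, $K$ is obtained from $K'$ by attaching $l$ cells of dimension $n-2$ and $l$ cells of dimension $n$. The primary obstruction to deforming $K$ into $K'$ lies in $H^{n-2}(K)^l$. Its components are the images of the Thom classes of the $l$ core spheres, which lie in
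$$H^{n-2}(K,K')\cong H^{n-2}(\nu,\partial\nu).$$

These images are the classes $\pm\Delta/\sigma_i$. Indeed, restricting from $\nu$ to a point of the $i$-th core lifts $K'\times S^2\to K\times K$ to $X_2$. This lifts $\Delta/\sigma_i$ to $H^{n-2}(K,K')$. By naturality the lift can be computed in the manifold $\nu^+$, where it is the Thom class of that core. We fix the signs by orienting the normal disks.

By changing a deformation of $L$ into $K'$ on the $(n-3)$-cells, we can change its obstruction cocycle by any coboundary. Choose a deformation $\phi\colon L\to K'$ with obstruction cocycle $(e_1^*,\dots,e_l^*)$. Then
$$H_{n-2}(K,L)\to H_{n-2}(K,K')\quad\text{is an isomorphism.}\tag{6.1}$$
Since $H_{n-1}(K,K')=0$, the sequence of the triple gives $H_i(K',L)=0$ for $i\leq n-2$. The map $\phi$ is an isomorphism on $\pi_1$, so it is $(n-2)$-connected.

**Step 2: Attaching the neighborhoods.** Apply Proposition 6.1 to the excisive module $X^\nu$ and the map $\phi$. We obtain a manifold $M'\simeq L$ and a point of $X(A)$, where $A=\nu\sqcup M'$. Put $N=\partial M'$ and $C=K\setminus A=K'\setminus M'$.

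By Proposition 4.4 for $X^\nu$, the map $N\to C$ is an isomorphism on $\pi_1$ and has the same relative homology as $\phi$. It is therefore $(n-2)$-connected.

Let $P$ be $\partial\nu$ with an open disk removed from each component. It has dimension $n-1\geq5$ and handle dimension $n-3$, and it is convergent by Lemma 2.4. The map $P\to C$ deforms into $N$ for dimension reasons. Theorem 5.2 with $q=n-3$ gives a manifold $M=A_\alpha$ and a map $E_M\to X$.

**Step 3: The map is an equivalence.** We have $\pi_1M=\pi_1M'=\pi$. The groups $H_*(M,M')\cong H_*(\nu,P)$ and $H_*(K,M')$ are concentrated in degree $n-2$. Consider the commutative square
$$\begin{array}{ccc}
H_{n-2}(M,M')&\to&H_{n-2}(M,M\setminus\nu)\\
\downarrow&&\downarrow\\
H_{n-2}(K,M')&\to&H_{n-2}(K,K').
\end{array}$$
The top map is an isomorphism, because $M\setminus\nu\simeq M'\cup_P\partial\nu$ is obtained from $M'$ by attaching $(n-1)$-cells. The right map is one by Proposition 4.4, and the bottom map is (6.1). Hence $M\to K$ is an equivalence. By Lemma 4.3(c), so is $E_M\to X$.

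**Step 4: Admissibility.** Let $N^\circ$ be the closure of $N\setminus\alpha(P)$. The boundary $\partial M$ is obtained from $N^\circ$ by capping its boundary spheres with disks. So $\partial M$ is connected, and van Kampen's theorem gives
$$\pi_1\partial M\cong\pi_1N^\circ\cong\pi_1N\cong\pi_1M.$$
The $\mathbb Z\pi$-module $\pi_2N$ surjects onto $\pi_2M$. By Mayer–Vietoris in the universal cover, it is generated by classes from $N^\circ$ and from $P$. Since $w_2$ vanishes on $P$, every value of $w_2$ on $\pi_2M$ is attained on $\pi_2\partial M$. ∎

### 6.3. Proof of Theorem 1.2

We use Wall's theorem on geometrical connectivity [Wa2]: if $(M,\partial M)$ is $r$-connected and $r\leq n-4$, then $M$ has handle dimension at most $n-r-1$.

Let $M$ be admissible. With $r=1$ we see that $M$ has handle dimension at most $n-2$. Moreover,
$$H_2(\tilde M,\partial\tilde M)=\mathrm{coker}(\pi_2\partial M\to\pi_2M).$$
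By admissibility, every element of this cokernel has a representative on which $w_2$ vanishes. By (4.4), $E_M$ has dual spheres. So the functor is well defined.

The cokernel is a finitely generated $\mathbb Z\pi$-module, being the lowest homology of a finite free complex. Represent generators by disjoint framed 2-spheres and perform surgery on them. The result is 2-connected relative to its boundary, so it has handle dimension at most $n-3$. By Theorem 2.2 and Lemma 2.4, $M$ is convergent. Hence the functor is fully faithful.

Modules of configuration space type are excisive, so Theorem 6.2 gives essential surjectivity. ∎

## 7. Poincaré duality and proof of Theorem 1.1

In this section $X$ is of configuration space type, and $K$ is simply connected with finitely generated homology groups. For $z\in H_n(K;R)$ put
$$\deg z=\Delta/z\in H^0(K;R)=R.$$
Up to sign, this is the image of $z$ in $H_n(K,K\setminus y;R)\cong R$, for any $y$.

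### 7.1. Duality is automatic

The next proposition is where the integral theory departs from the rational one. Its proof is a localization argument in the style of Smith theory.

**Proposition 7.1.** *For every prime $p$, the groups $H_m(K;\mathbb F_p)$ vanish for $m>n$, and $\deg\colon H_n(K;\mathbb F_p)\to\mathbb F_p$ is injective.*

*Proof.* Coefficients are $\mathbb F_p$. Let $\bar\rho$ be the reduced real regular representation of the cyclic group $C_p$. Its Euler class $\epsilon\in H^{p-1}(BC_p)$ is not a zero divisor. Let $i\colon K\to K^p$ be the diagonal.

We recall the following facts from [SE, Chapter VII]. The Borel cohomology $H^*_{C_p}(K^p)$ is spanned by transfers and by classes $v\,\mathrm P(b)$. Here $v\in H^*(BC_p)$, the element $b$ runs through a homogeneous basis of $H^*(K)$, and $\mathrm P(b)$ is the extended power, of degree $p|b|$. The map $i^*$ kills transfers, and
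$$i^*\mathrm P(b)=c_{|b|}\,\epsilon^{|b|}\otimes b+(\text{terms of higher degree in }K),\qquad c_{|b|}\in\mathbb F_p^\times .$$

Now apply $X\otimes-$ to the blow-up square of the small diagonal $U\subset U^p$. Since $X$ is of configuration space type, we get an equivariant pushout
$$K^p\simeq Y\cup_{S(T\otimes\bar\rho)}K,\qquad Y=X\otimes\big((-)^p\setminus\text{diagonal}\big).$$
The Thom isomorphism defines a Gysin map $i_!$ of degree $(p-1)n$. The composite $i^*i_!$ is multiplication by the Euler class of $T\otimes\bar\rho$. So for $0\neq a\in H^m(K)$,
$$i^*i_!(a)=\pm\epsilon^n\otimes a+(\text{terms of higher degree in }K).$$

Write $i_!(a)=\sum_bv_b\mathrm P(b)+(\text{a transfer})$. Comparing the terms of lowest degree in $K$ shows that the least $|b|$ with $v_b\neq0$ is $m$. Hence $m+(p-1)n\geq pm$, that is, $m\leq n$. This proves the first assertion.

Let $m=n$. Then the nonzero $v_b$ are scalars, and $\sum v_bb=ca$ with $c\neq0$. Forget the equivariance and evaluate on $z^{\otimes p}$, for $z\in H_n(K)$. Transfers vanish on this invariant class, so
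$$\langle i_!(a),z^{\otimes p}\rangle=\pm\sum_bv_b\langle b,z\rangle^p=\pm c\,\langle a,z\rangle .\tag{7.1}$$

The complement of the small diagonal is the union of the open sets $\{x_1\neq x_j\}$. The product of the corresponding $p-1$ Thom classes therefore lies in $H^{(p-1)n}(K^p,Y)\cong H^0(K)$. Restricting to one disk shows that it is, up to sign, the Thom class of the small diagonal. Thus, nonequivariantly,
$$i_!(a)=\pm\,\mathrm{pr}_1^*(a)\,\Delta_{12}\cdots\Delta_{1p}.$$
So the left side of (7.1) equals $\pm\langle a,z\rangle(\deg z)^{p-1}$. If $\deg z=0$, then $\langle a,z\rangle=0$ for all $a$, and $z=0$. ∎

**Corollary 7.2.** *Suppose $H_n(K;\mathbb Z)\neq0$. Then this group is infinite cyclic, generated by a class $[K]$ of degree one. The map $\Delta/-\colon H_i(K;R)\to H^{n-i}(K;R)$ is onto for $R=\mathbb Z$, and bijective for every field $R$.*

*Proof.* By Proposition 7.1 and finite generation, the integral homology of $K$ vanishes above degree $n$, and $H_n(K)$ is free. The degree map is injective on $H_n(K)/p$ for every $p$. This gives the first assertion.

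By (4.1) for $r=1$, the class $\Delta$ comes from the Thom class of the tangent bundle on the diagonal. Hence $(a\times1)\Delta=(1\times a)\Delta$ for all $a\in H^*(K;R)$. Slant product with $[K]$ gives
$$a=\pm\Delta/(a\cap[K]).$$
So $\Delta/-$ is onto. Over a field it is bijective, by comparing total dimensions. ∎

### 7.2. Proof of Theorem 1.1(a)

Choose a disk $D$ in $X$, and put $X^\circ=X^D$ and $K^\circ=K\setminus D$. The module $X^\circ$ is excisive, and $K=K^\circ\cup e^n$.

Since $\deg[K]=1$, the space $K^\circ$ has the homology and cohomology of $K$ below degree $n$, and none in degrees $\geq n$. By Corollary 7.2, $H^{n-1}(K;R)\cong H_1(K;R)=0$ for all fields $R$. So the simply connected space $K^\circ$ is equivalent to a finite complex of dimension at most $n-2$.

By naturality of $\Delta$, Corollary 7.2 and the assumption $w_2=0$, the module $X^\circ$ has dual spheres. Theorem 6.2 gives $X^\circ\simeq E_{M_0}$, where both $M_0$ and $\Sigma=\partial M_0$ are simply connected.

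By (4.4) and Corollary 7.2, the map $H_i(M_0)\to H_i(M_0,\Sigma)$ is an isomorphism for $0<i<n$, over every field. Hence $\Sigma$ is a homotopy sphere.

Let $M_0'$ be a second manifold as in the theorem. By Theorem 1.2 there is an embedding of $M_0$ into the interior of $M_0'$ that is a homotopy equivalence. By van Kampen's theorem and excision, the region between the two boundaries is a simply connected h-cobordism. It is a product [Sm], so $M_0\cong M_0'$. ∎

### 7.3. Proof of Theorem 1.1(b)

By the generalized Poincaré theorem [Sm], $\Sigma$ is homeomorphic to $S^{n-1}$. So $M=M_0\cup\mathrm{cone}(\Sigma)$ is a topological manifold. Let $x$ be the cone point.

The equivalence $E_{M_0}\to X^\circ$ gives a point of $X(D\sqcup M_0)$. Put $C=K\setminus(D\sqcup M_0)$. We claim that both maps
$$\partial D\longrightarrow C\longleftarrow\Sigma\tag{7.2}$$
are equivalences.

By Proposition 4.4 for $X^\circ$, the space $C$ is simply connected and $H_*(C,\Sigma)\cong H_*(K^\circ,M_0)=0$. This handles $\Sigma$. By Proposition 4.4 for $X$,
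$$H_n(K,C)\cong H_n(D,\partial D)\oplus H_n(M_0,\Sigma).$$
The class $[K]$ has local degree $\pm1$ at every point, so both of its components here are generators. Its boundary in $H_{n-1}(C)$ is zero. Hence $[\partial D]=\pm[\Sigma]$ in $H_{n-1}(C)$, which proves the claim.

We now fill in the missing point in two ways. We work with $\Lambda$-sequences, that is, contravariant functors from finite sets and injections to spaces. Let $Y=\mathrm{Conf}_\bullet(\mathring M_0)$. For a space $B$, let $Y[B]$ be the $\Lambda$-sequence of configurations in $\mathring M_0\sqcup B$ with at most one point in $B$:
$$Y[B]_r=Y_r\sqcup\coprod_{i=1}^rB\times Y_{r-1}.$$

A point of $C$ is, up to the action of $O(n)$, an extension of $E_{M_0}\to X^\circ$ over $M_0\sqcup\mathbb R^n$. Restriction to configurations in $M_0\sqcup\{0\}$ is $O(n)$-invariant. It therefore defines a map of $\Lambda$-sequences $Y[C]\to X^\circ_\bullet$. For a space $B$ over $C$ put
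$$\mathcal Q(B)=X^\circ_\bullet\cup_{Y[B]}Y[*].$$
By (7.2), $\mathcal Q(\partial D)\simeq\mathcal Q(C)\simeq\mathcal Q(\Sigma)$. It remains to identify the two outer terms.

*The term $\mathcal Q(\partial D)$.* The map $E_{D^+\sqcup M_0}\to X$ gives a square of $\Lambda$-sequences
$$\begin{array}{ccc}Y[D^+\setminus D]&\to&Y[D^+]\\ \downarrow&&\downarrow\\ X^\circ_\bullet&\to&X_\bullet .\end{array}\tag{7.3}$$
Its left map is the one induced by $\partial D\to C$. Take the fiber of (4.1) over the center of $D$, in the factor $K$. This shows that $X_r$ is obtained from $X_r^\circ$ by attaching $r$ copies of $D^n\times X^\circ_{r-1}$ along $S^{n-1}\times X^\circ_{r-1}$.

Do the same for the module $E_{D^+\sqcup M_0}$, and restrict to the components with at most one point in $D^+$. This gives the corresponding description of the top row of (7.3), with $Y_{r-1}$ in place of $X^\circ_{r-1}$. The two descriptions are compatible by naturality of (4.1), and $Y_{r-1}\to X^\circ_{r-1}$ is an equivalence. So (7.3) is a pushout, and $\mathcal Q(\partial D)\simeq X_\bullet$.

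*The term $\mathcal Q(\Sigma)$.* Identify $M_0^+$ with $M\setminus x$, so that $X^\circ_\bullet\simeq\mathrm{Conf}_\bullet(M\setminus x)$. Let $O=M\setminus M_0\cong\mathbb R^n$. The open subsets $\mathrm{Conf}_r(M\setminus x)$ and $Y[O]_r$ of $\mathrm{Conf}_r(M)$ intersect in $Y[O\setminus x]_r$. Their unions therefore form a $\Lambda$-subsequence equivalent to $\mathcal Q(\Sigma)$.

In each arity, both this union and $\mathrm{Conf}_r(M)$ are simply connected. By the Thom isomorphism, their homologies relative to $\mathrm{Conf}_r(M\setminus x)$ are
$$\bigoplus_{i=1}^rH_{*-n}\big(\mathrm{Conf}_{r-1}(\mathring M_0)\big)\qquad\text{and}\qquad\bigoplus_{i=1}^rH_{*-n}\big(\mathrm{Conf}_{r-1}(M\setminus x)\big),$$
and the inclusion induces an isomorphism between them. Hence $\mathcal Q(\Sigma)\simeq\mathrm{Conf}_\bullet(M)$.

Altogether $X_\bullet\simeq\mathrm{Conf}_\bullet(M)$ as $\Lambda$-sequences. ∎

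## 8. Applications

We specialize to the unframed little disks operad $E_n$. Its right $\Lambda$-modules are the presheaves on parallelized disks with contractible value at $\emptyset$. Equivalently, they are modules $X$ in our sense with a trivialization of the tangent bundle. The space in arity $r$ is then $X_r$.

**Corollary 8.1.** *Let $n\geq6$ and let $\mathsf M$ be a right $\Lambda$-module of configuration space type over $E_n$. Suppose that $\mathsf M(1)$ is simply connected with finitely generated homology groups. Then exactly one of the following holds.*

*(a) $H_i(\mathsf M(1);\mathbb Z)=0$ for all $i\geq n$.*

*(b) There is a closed topological $n$-manifold $M$, smooth and parallelizable away from one point, with $\mathsf M\simeq\mathrm{Conf}_\bullet(M)$ as $\Lambda$-sequences.*

*If $n$ is odd, the manifold in (b) can be chosen smooth.*

*Proof.* There is no homology above degree $n$, by Proposition 7.1. If $H_n\neq0$, then Theorem 1.1 applies. The tangent bundle of $M_0$ is pulled back from $\mathsf M(1)$, so it is trivial. For odd $n$, a homotopy sphere bounding a parallelizable $n$-manifold is standard [KM]. ∎

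For example, no such module has arity one part $S^2\vee S^n$, or any other simply connected finite complex with $H_n\neq0$ that is not homotopy equivalent to a closed manifold. Rationally all of these occur, by the examples of [Wi] with zero diagonal element.

**Corollary 8.2.** *For $n\geq6$, the homotopy automorphism group $\mathrm{Aut}^h(E_n)$ acts on the $\infty$-category of parallelized admissible $n$-manifolds, compatibly with its action on right $E_n$-modules.*

*Proof.* Restriction along an automorphism of $E_n$ changes neither the underlying $\Lambda$-sequence of a module nor its induction to the commutative operad. The diagonal class depends, up to sign, only on the $\Lambda$-sequence. So the action preserves the full subcategory that Theorem 1.2 identifies with parallelized admissible manifolds. ∎
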